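# Constant-round key agreement is impossible in the quantum random oracle model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two quantum parties query a random function in superposition, keep arbitrary quantum memory, and exchange a constant number of classical messages. We prove that an eavesdropper making polynomially many classical queries guesses one party's key almost as well as the other party does. No assumption is made on the probability of agreement. This was open even for two messages. The main new tool is a procedure that moves a quantum witness from one oracle to an independent one, except on a sparse set of positions.

## 1. Introduction

Barak, Crubillé and Dal Lago [1] ask what cryptography is possible when the scheme itself receives a function as a black box. They show that fixing a few influential values of the function makes the output of an efficient deterministic algorithm almost constant. They conclude that such algorithms cannot hash or authenticate functions.

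We study the question for *interacting quantum* algorithms and for key agreement. Our attack also reads influential values of the function.

**Model.** The oracle is a uniform string $z\in\{0,1\}^N$. A query is the map $|i,c\rangle\mapsto|i,c\oplus z_i\rangle$, possibly controlled. A function with longer outputs is treated as a table of bits. Alice and Bob start in a product state and make at most $q$ queries in total. They exchange $r$ classical messages and output keys $k_A,k_B$. Their memory and computation are unrestricted. Eve sees the messages and is charged only for queries.

**Previous results.** Impagliazzo and Rudich [2] and Barak and Mahmoody [3] broke all classical protocols. Austrin et al. [4] began the study of the quantum problem. The best known attacks each need a substantial restriction.

- Li, Li, Li and Liu [5] handle any number of rounds, provided the keys agree with probability exactly one.
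- Kitagawa, Nishimaki, Villányi and Yamakawa [6] allow errors, but require one party's queries, or all queries before the last round, to be classical.
- After Turturean's proof of the Aaronson–Ambainis conjecture [7], Cakan, Khurana and Tomer [9] and Cojocaru [10] ruled out public-key encryption with classical keys. Cojocaru also breaks two-message protocols in which Alice's memory is classical or can be prepared again from a short description. He leaves general quantum memory open.

**Theorem 1.** There is an absolute constant $C$ with the following property. Let $N\ge2$, $q,r\ge1$ and $0<\varepsilon\le1/2$. For every protocol as above, there is an eavesdropper who makes at most
$$\left(\frac{q\log_2N}{\varepsilon}\right)^{C^r}$$
classical queries and outputs $k_E$ with
$$\Pr[k_E=k_A]\ \ge\ \Pr[k_A=k_B]-\varepsilon .$$

For constant $r$ the attack is polynomial. The case $r=2$ answers the question in [10]. It rules out encryption with classical public keys and ciphertexts even when the secret key is an arbitrary quantum state. The exponent grows with $r$, and protocols with errors and polynomially many rounds remain open.

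**Idea of the proof.** Alice may announce a hash value and keep a superposition of its preimages. Nobody can efficiently prepare that state again. We show that an equally useful state can be prepared for a slightly different oracle.

Start with a private oracle and a good state for it. Replace the private oracle by the real one, one slice at a time, and reject a replacement if it would destroy the state. A counting argument shows that few slices are rejected (Section 4).

In each round we replace the listening party's memory by such a preparation. The resulting preparations are nested, and the older ones make far more queries than Eve can afford in later rounds. Section 3 gives a concentration bound that does not depend on those query counts. Sections 5 and 6 carry out the induction.

## 2. Preliminaries

All Hilbert spaces and message sets are finite. Expectations over a cube are uniform unless stated otherwise, and $\mu$ is the uniform measure. Write $\Delta(\omega,\omega')$ for the set of bits where two strings differ, $\omega^j$ for $\omega$ with bit $j$ flipped, and $\lambda(S)=\sum_{j\in S}\lambda(j)$.

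A **state over a cube** is a function $\varphi:\{0,1\}^m\to\mathcal H\otimes\mathcal H'$ with $\mathbb E\|\varphi\|^2=1$. It describes a classical string $\omega$ with density $\|\varphi(\omega)\|^2$ together with a register $\mathcal H$. Nobody touches the purifying register $\mathcal H'$. Moving $\varphi$ by $\delta$ in $L^2$ changes the expectation of any $[-1,1]$-valued experiment by at most $2\delta$.

For any Hilbert-space-valued function put
$$\mathrm{Inf}_j(\varphi)=\tfrac14\mathbb E\|\varphi(\omega)-\varphi(\omega^j)\|^2=\sum_{S\ni j}\|\hat\varphi(S)\|^2,\qquad I(\varphi)=\sum_j\mathrm{Inf}_j(\varphi).$$
For a random string $e$ independent of $\omega$, the Fourier expansion gives
$$\mathbb E\|\varphi(\omega\oplus e)-\varphi(\omega)\|^2\le4\sum_j\Pr[e_j=1]\,\mathrm{Inf}_j(\varphi).\tag{1}$$
The part of $\varphi$ above degree $d$ has squared norm at most $I(\varphi)/d$. If $\varphi$ has degree at most $d$ and norm at most one, then $I(\varphi)\le d$. In that case Bonami's inequality gives $\mathbb E\|\varphi\|^4\le9^d$, so for every set $E$,
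$$\mathbb E\big[\|\varphi\|^21_E\big]\le3^d\mu(E)^{1/2}.\tag{2}$$

We use two further results. A *fractional certificate* for a Boolean function $f$ at $x$ is a vector $\lambda_x\ge0$ such that $\lambda_x(\Delta(x,y))\ge1$ whenever $f(y)\ne f(x)$.

**Theorem A** (Turturean [7]; stated as the "weighted all-pairs inequality" in [8]). Let $f:\{0,1\}^m\to\{0,1\}$ be nonconstant, with a fractional certificate $\lambda_x$ at each $x$. For all positive $w_1,\dots,w_m$,
$$\sum_j\frac{\Pr[f(x)\ne f(x^j)]}{w_j}\ \ge\ 4\,\mathbb E_{x,y}\left[\frac{1[f(x)=1,\ f(y)=0]}{\sum_{j\in\Delta(x,y)}w_j\lambda_x(j)\lambda_y(j)}\right].$$

A unitary *block-encodes* a matrix if that matrix is its corner block. Calls to a unitary may be controlled or inverted.

**Theorem B** (Gilyén, Su, Low and Wiebe [11]).

1. Products and signed convex combinations of block-encoded matrices can be block-encoded with one call to each.
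2. Let $V$ be Hermitian and block-encoded, and let $g$ be a real polynomial of degree $k$ with $|g|\le1/2$ on $[-1,1]$. Then $g(V)$ can be block-encoded with $O(k)$ calls.
3. If a fixed constant multiple of an isometry $J$ is block-encoded to within $\delta$, then $O(1)$ calls implement $J$ to within $O(\delta)$ in operator norm.

## 3. Concentration with two kinds of dependence

The next lemma allows two kinds of certificate. The first has bounded mass and is small on average. The second has unrestricted mass but is pointwise small in $\ell_{3/2}$. Related exponential forms of the Aaronson–Ambainis theorem appear in [9, 10, 12].

**Lemma 2.** Let $K\ge1$, let $L$ be a positive integer, and let $\eta<(48KL)^{-2}$. Let $f:\{0,1\}^m\to\mathbb R$ and $\mu(\mathcal G)\ge3/4$. Suppose each $\omega\in\mathcal G$ has vectors $\alpha_\omega,\beta_\omega\ge0$ with
$$|f(\omega')-f(\omega)|\le1+(\alpha_\omega+\beta_\omega)(\Delta(\omega,\omega'))\quad\text{for all }\omega'.$$
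Suppose also that $\|\alpha_\omega\|_1\le K$, that $\|\beta_\omega\|_{3/2}\le\eta$, and that $\mathbb E[1_{\mathcal G}\alpha_\omega(j)]\le\eta$ for every $j$. Then
$$\mu\{\omega\in\mathcal G:|f(\omega)-\operatorname{med}f|\ge4\}\le2e^{-L}.$$

*Proof.* Take the median to be $0$. By symmetry it suffices to bound the upper tail. Put $\lambda=\alpha+\beta$, $A=\mathcal G\cap\{f\le0\}$ and $B=\mathcal G\cap\{f\ge4\}$. Then $\mu(A)\ge1/4$. Suppose $\mu(B)>e^{-L}$.

Let $d(\omega)=\min_{y\in B}\lambda_y(\Delta(y,\omega))$, attained at $y=\pi(\omega)$, and let $B_s=\{d\le s\}$. On $B_1$ we have $f\ge2$. Hence, for $0\le s\le1$, the set $A$ is disjoint from $B_s$, and $\lambda_x$ is a fractional certificate for $1_{B_s}$ at every $x\in A$.

Put $\kappa=1/(2L)$. By pigeonhole there is $s_0\in[0,1-2\kappa]$ with
$$m_0:=\mu(B_{s_0+2\kappa})\le e\,\mu(B_{s_0}).$$
For all $y,\omega$ we have
$$d(\omega)\le d(y)+\lambda_{\pi(y)}(\Delta(y,\omega)).\tag{3}$$
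So for $s\in[s_0+\kappa,s_0+2\kappa]$, the vector $\lambda_{\pi(y)}/\kappa$ is a fractional certificate for $1_{B_s}$ at every $y\in B_{s_0}$. At all remaining points use the all-ones certificate. Define
$$u_j=\mathbb E[1_A(x)\lambda_x(j)],\qquad v_j=\mathbb E[\lambda_{\pi(y)}(j)\mid y\in B_{s_0+2\kappa}].$$

Apply Theorem A to $1_{B_s}$ and average over $s$ in this interval. By (3), the left side averages to at most $(2m_0/\kappa)\sum_jv_j/w_j$. On the right side keep only the pairs in $B_{s_0}\times A$, which have measure at least $m_0/(4e)$. By Cauchy–Schwarz, the right side is at least $m_0\kappa/(4e^2\sum_jw_ju_jv_j)$. Take $w_j=(u_j+\delta)^{-1/2}$ and let $\delta\to0$. This gives
$$\sum_jv_j\sqrt{u_j}\ge\frac{\kappa}{e\sqrt8}\ge\frac1{16L}.$$

On the other hand, $\|u\|_\infty\le2\eta$ and $\|u\|_{3/2}\le2K$. Split $v$ into its $\alpha$ and $\beta$ parts. Hölder's inequality gives
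$$\sum_jv_j\sqrt{u_j}\le K\sqrt{2\eta}+\eta\sqrt{2K}\le3K\sqrt\eta<\frac1{16L},$$
a contradiction. ∎

**Flatness.** A family of unit vectors $(\psi_\omega)$ is **$\theta$-flat** if, for every $\omega$ outside a set of measure $e^{-1/\theta}$, there is $\lambda_\omega\ge0$ with
$$\|\lambda_\omega\|_{3/2}\le\theta,\qquad\|\psi_{\omega'}-\psi_\omega\|^2\le\theta+\lambda_\omega(\Delta(\omega,\omega'))\quad\text{for all }\omega'.\tag{4}$$

A *mixture* of families is their weighted direct sum. A mixture of $\theta$-flat families is $5\theta$-flat. To see this, discard those $\omega$ that are exceptional for components of total weight above $\theta$, and average (4) over the other components.

Consider an algorithm that starts from a fixed vector and interleaves fixed unitaries with $K$ steps $U_k(\omega)$. Let $\xi_k(\omega)$ be its state just before step $k$. Call the algorithm **$\theta$-flat** if each step is of one of two kinds:

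- a query to $\omega$;
- a unitary for which $\|(U_k(\omega')-U_k(\omega))\xi_k(\omega)\|^2$ obeys a bound of the form (4).

The exceptional set must be common to all steps. Let $W_\omega(j)$ be the sum, over the query steps, of the probability that the address is $j$.

**Lemma 3.** There is an absolute constant $C_0$ with the following property. Let $D\ge\max(K,\log_2m,2)$ be an integer and $\theta\le D^{-C_0}$. Consider a $\theta$-flat $K$-step algorithm on $\{0,1\}^m$ with acceptance probability $f$.

(a) If $\mathbb EW_\omega(j)\le\theta$ for all $j$, then $|f-\mathbb Ef|\le1/D$ outside a set of measure $e^{-D}$.

(b) Under the same hypothesis, the final states form a $(1/D)$-flat family.

(c) With no hypothesis on $W$, let $\varphi$ be a state over the cube with $I(\varphi)\le D$ and all influences at most $\theta$. Then $|\mathbb E[\|\varphi\|^2f]-\mathbb Ef|\le1/D$.

*Proof.* Write $\Delta=\Delta(\omega,\omega')$. For nonexceptional $\omega$, the hybrid argument [13] shows that the final state $\xi$ satisfies
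$$\|\xi(\omega')-\xi(\omega)\|^2\le K^2\theta+4KW_\omega(\Delta)+\lambda_\omega(\Delta),\qquad\|\lambda_\omega\|_{3/2}\le K^2\theta.\tag{5}$$

(a) Let $\delta=1/(16D)$. We have $|f(\omega')-f(\omega)|\le\delta/2+2\|\xi(\omega')-\xi(\omega)\|^2/\delta$. So Lemma 2 applies to $f/\delta$ with $\alpha=8KW/\delta^2$, $\beta=2\lambda/\delta^2$ and $L=2D$. Thus $f$ is within $4\delta$ of its median outside measure $3e^{-2D}$, which implies (a).

In (b) and (c) we use (a) with $D'=D^{30}$, enlarging $C_0$ accordingly.

(b) Apply (a) to the probability that query $k$ has address $j$, for every $k$ and $j$. Outside measure $Kme^{-D'}$ we obtain $\|W_\omega\|_\infty\le2K/D'$. Since $\|W_\omega\|_1\le K$, this gives $\|W_\omega\|_{3/2}\le K(2/D')^{1/3}$. Now use (5).

(c) Let $\eta=D^{-O(1)}$ be the threshold that (a) requires for $D'$. We use the greedy decision tree of [14]: while an unread bit has conditional expected weight above $\eta$, read it.

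Each read lowers the expected total weight of unread bits by more than $\eta$. So from any node the expected remaining depth is at most $K/\eta$. By repeated use of Markov's inequality, truncating at depth $O(KD'/\eta)$ affects measure at most $e^{-D'}$.

In every untruncated leaf the algorithm is $\eta$-flat, because $1/\theta$ is much larger than the depth. So (a) applies in each such leaf. We obtain a $[0,1]$-valued tree $g$ of depth $D^{O(1)}$ with $|f-g|\le1/D'$ outside a set $E$ of measure $2e^{-D'}$.

Truncating $\varphi$ at degree $d=D^{10}$ and using (2),
$$\|1_E\varphi\|_2\le\sqrt{D/d}+3^{d/2}\mu(E)^{1/4}.$$
Hence $\mathbb E|f-g|\le1/(4D)$ under both distributions.

Finally, replace the tree's answers by fresh uniform bits, from first to last. At each replacement the address is independent of $\omega$, so by (1) the cost is $O(\sqrt\theta)$. The total cost is at most $1/(2D)$. ∎

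## 4. Moving a witness to another oracle

Let $X$ be a sufficiently large power of two, and put $M=X^{31}$ and $p=X^{-6}$. A **layer** $\ell$ assigns to each $i\in[N]$ a label in $[M]$ and a bit. It is *active* at $i$ if the label is at most $pM$. Write $u\triangleleft\ell$ for the string $u$ overwritten by the bits of $\ell$ at its active positions. We encode layers as bit strings. *Block $i$* consists of all bits associated with position $i$.

**Lemma 4 (transport).** Let $\omega=(y,a)$, where $y\in\{0,1\}^N$ and each block $(y_i,a_i)$ takes at most $X$ values. Let $V(\omega)$ be Hermitian contractions on a space $\mathcal H$ of dimension at most $2^X$. Assume that
$$\sum_j\|(V(\omega^j)-V(\omega))\xi\|^2\le X^3\|\xi\|^2\quad\text{for all }\omega,\xi.\tag{6}$$
Assume also that $V(\omega)$ has an eigenvalue at least $v$ for at least an $e^{-3X}$ fraction of the $\omega$.

On input $u\in\{0,1\}^N$, the procedure below outputs a register $\mathcal H$, a string $a$ and a layer $\ell$, with these properties.

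(a) For uniform $u$, the expectation of $V(u\triangleleft\ell,a)$ on the register is at least $v-O(1/X)$.

(b) The purified output, as a state over $(u,a,\ell)$, has total influence at most $X^{100}$. It is independent of every block on which $V$ does not depend.

**The filter.** Let $\nu(h)=\mathbb E\operatorname{Tr}1[V\ge h]$. Then $\nu(v)\ge e^{-3X}$, and always $\nu\le e^X$. Put $\kappa=X^{-10}$. Since $(1+X^{-7})^{X^9}>e^{4X}$, there is $h\in[v-1/X+\kappa,v]$ with
$$\nu(h-\kappa)\le(1+X^{-7})\,\nu(h).\tag{7}$$
Let $g$ be $0$ below $h-\kappa$, $1$ above $h$, and linear in between. Define
$$F=g(V),\qquad\Pi=1[V\ge h-\kappa],\qquad Z=\mathbb E\operatorname{Tr}F^2\ge\nu(h).$$

**The procedure.**

1. Give each position an independent uniform label in $[M]$. *Slice $k$* is the set of positions with label $k$.
2. Prepare private strings $(x,a)$ and a register with joint density $F(x,a)^2/Z$. This does not involve $u$. As purification use the matrix $F(x,a)/\sqrt Z$, viewed as a vector. Set $y=x$.
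3. For $k=1,\dots,M$, let $y'$ be $y$ with slice $k$ replaced by the values of $u$. Write $F=F(y,a)$, $F'=F(y',a)$ and $T=FF'^2F$. Apply the measurement with operators
$$\text{accept: }F'F(2-T)^{1/2},\qquad\text{reject: }1-T.$$
On acceptance set $y=y'$. Stop after $(1-p)M$ acceptances.
4. Permute the labels so that the first $pM$ unreplaced slices become the active ones. Output the register, $a$, and the layer formed by the new labels and the bits $x$.

The measurement is valid because $T(2-T)+(1-T)^2=1$. Let $J(y,y',a)$ be its isometry. The list of outcomes is kept in the purifying register. The string $y$ is never written down, since it is determined by $u$, $x$, the labels and the outcomes. The accept/reject step is a relative of Marriott–Watrous rewinding [15] and quantum Metropolis sampling [16].

*Proof of Lemma 4.* Matrix norms in this proof are Hilbert–Schmidt norms.

*The filter has small total influence.* Let $V,V'$ have eigenbases $(\xi_\alpha),(\xi'_\beta)$, indexed by eigenvalues with multiplicity. Then
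$$\|g(V)-g(V')\|^2=\sum_{\alpha,\beta}|g(\alpha)-g(\beta)|^2|\langle\xi_\alpha,\xi'_\beta\rangle|^2.$$
A term vanishes unless $\alpha$ or $\beta$ is at least $h-\kappa$. Each term is at most $\kappa^{-2}|\langle\xi_\alpha,(V-V')\xi'_\beta\rangle|^2$. So the sum is at most
$$\kappa^{-2}\big(\|(V-V')\Pi\|^2+\|(V-V')\Pi'\|^2\big).$$
By (6) and $\mathbb E\operatorname{Tr}\Pi\le2Z$,
$$I(F)\le X^{23}Z.\tag{8}$$

*An invariant.* Fix the labels and ignore the stopping rule. We claim that after every step the joint density $\rho(y,a)$ of the current strings and the register is supported in the range of $F(y,a)$ and satisfies
$$\rho(y,a)\preceq\Pi(y,a)/Z.\tag{9}$$

This holds initially. The support condition persists, because acceptance maps into the range of $F'$ and $1-T$ preserves the range of $F$.

Before step $k$, the values of $u$ on slice $k$ are uniform and independent of everything else. So the proposal $y\to y'$ is symmetric. The acceptance operator for the reverse move $y'\to y$ is $A=FF'(2-F'F^2F')^{1/2}$, and $AA^*=2T-T^2$. The new density at $(y,a)$ is therefore
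$$\mathbb E_{y'}\big[A\rho(y',a)A^*+(1-T)\rho(y,a)(1-T)\big]\preceq\frac1Z\,\mathbb E_{y'}\big[2T-T^2+(1-T)^2\big]=\frac1Z.$$
Together with the support condition, this proves (9). With the stopping rule, (9) still holds on the branch that has not yet stopped.

*Proof of (a).* Again ignore the stopping rule. By (9), step $k$ rejects with probability at most $\mathbb E[\operatorname{Tr}\Pi-\operatorname{Tr}T]/Z$. Moreover,
$$\mathbb E\operatorname{Tr}T=\mathbb E\operatorname{Tr}F^4-\tfrac12\mathbb E\|F^2-F'^2\|^2\ge\nu(h)-2\,\mathbb E\|F-F'\|^2.$$
By (1) and (7), the rejection probability is at most
$$X^{-7}+\frac4Z\sum_{i\in\text{slice }k}\mathrm{Inf}_{y_i}(F).$$
By (8), the expected number of rejections is at most $X^{24}+4X^{23}$. Since $pM=X^{25}$, the procedure reaches $(1-p)M$ acceptances with probability $1-O(1/X)$. In that case $u\triangleleft\ell=y$, and the register lies in the subspace where $V(y,a)\ge h-\kappa\ge v-1/X$.

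*Proof of (b).* Let $\Phi$ be the purified state before relabelling, as a function of $u,x,a$ and the labels. Let $\Phi'$ be its value after block $i$ is resampled. Telescope $\Phi'-\Phi$ over the initial vector and the $M$ isometries.

For a fixed list of earlier outcomes, resampling changes the arguments of $J(y,y',a)$ only in $(y_i,y'_i,a_i)$. There are at most $2X$ such changes, and we bound the actual one by the sum over all of them. For a fixed change, (9) bounds the mean squared effect on the state by $\mathbb E\|\delta J\|^2/Z$.

The eigenbasis formula above shows that Lipschitz functions are Lipschitz in Hilbert–Schmidt norm. Hence $\|\delta J\|=O(\|\delta F\|+\|\delta F'\|)$. By (1) and Cauchy–Schwarz,
$$\mathbb E\|\Phi'-\Phi\|^2\le O(M^2X)\sum_{j\in\text{block }i}\mathrm{Inf}_j(F)/Z.$$

For each list of outcomes, relabelling permutes the possible values of each block. It therefore leaves the left side unchanged. That quantity bounds the influence of each of the $O(\log X)$ bits in the block. Summing with (8) gives total influence $O(X^{86}\log X)\le X^{100}$. The last assertion of (b) follows from the same display. ∎

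## 5. Intermediate experiments

**Normal form.** Divide the protocol into $R\le r+2$ alternating stages. In each stage the *speaker* makes exactly $q$ queries, padding if necessary, and sends a possibly empty message. The other party is the *listener*. Alice speaks last. Afterwards both parties obtain their keys by measurements without queries.

We may assume that each party stores at most $\lceil q\log_2(N+1)\rceil$ qubits between stages. Indeed, purify the party's computation before padding. For a fixed transcript, its unnormalized state is a polynomial of degree at most $q$ in $z$. It therefore lies in a fixed subspace of dimension at most $(N+1)^q$. Compress that subspace, and extend the compression arbitrarily to a channel.

The **score** of an execution is
$$1[k_A=k_B]-1[k_E=k_A].$$
We must make its expectation at most $\varepsilon$.

**Parameters.** Let $X_1$ be the least power of two above a sufficiently large constant times $Rq\log_2N/\varepsilon$. For a sufficiently large absolute integer constant $c$, put
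$$X_{t+1}=X_t^{100},\qquad Y_{R+1}=X_{R+1}^{\,c},\qquad Y_t=Y_{t+1}^{\,c}.$$
The $X_t$ increase with time, while the $Y_t$ decrease. Implicit constants below do not depend on $c$.

**Layers.** At stage $t$ there are layers numbered $1,\dots,t-1$. Layer $s$ uses the parameter $X_s$ and belongs to the listener of stage $s$. Write $a$ for the current listener's layers and $b$ for the current speaker's.

Given a *base* $y\in\{0,1\}^N$, form the oracle $z(y,a,b)$ as follows. Apply layers $t-1,\dots,1$ to $y$ in that order, and then impose a public list of fixed values. Write $z(y,b)$ for the result when the listener's layers are omitted. Each block of $(y,a,b)$ takes at most $X_t$ values.

A **source for stage $t$** is a state $\psi$ over $(y,b)$, on the speaker's register, such that:

- $\psi_y:=\psi(y,\cdot)$ is a unit vector for every $y$, and this family is $(1/Y_t)$-flat;
- every influence of $\psi$ is at most $1/Y_t$;
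- $I(\psi)\le X_t$.

Call a source *strong* if it is $1/(5Y_t)$-flat. Every mixture of strong sources is a source.

A **world at stage $t$** consists of a past transcript, a public list, a source $\psi$, and a state $\varphi$ over $(y,a)$ of degree at most $X_t$ on the listener's register. It is run in three steps:

1. Draw $(y,a)$ and the listener's register from $\varphi$.
2. Draw $b$ and the speaker's register from $\psi_y$.
3. Run stages $t,\dots,R$ with the oracle $z(y,a,b)$.

Eve knows the description of the world. She sees the messages and queries the same oracle. At stage $R+1$, Alice counts as the listener.

The next proposition turns a listener with small influences into a source.

**Proposition 5.** There is an absolute constant $c_1$ such that the following holds for all sufficiently large $c$. Let $t\le R$, $X=X_t$ and $Y=Y_{t+1}$. Let $\psi$ be a source for stage $t$.

Consider a test that receives the listener's register, the string $a$ and one copy of $\psi_y$. It makes $O(Y)$ queries to $y$ and outputs a number in $[-1,1]$. Suppose it has expectation $v_0$ on a state $\varphi$ of degree at most $X$, all of whose influences are at most $Y^{-c_1}$.

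Then there is a strong source $\psi'$ for stage $t+1$ with this property. Draw $u$ uniformly, draw the register and $(a,\ell)$ from $\psi'_u$, and run the test with $y=u\triangleleft\ell$. The expectation is at least $v_0-O(1/X)$.

*Proof.* Let $V(y,a)$ be the Hermitian contraction giving the test's expectation.

*Smoothing.* Fix $G\subseteq[N]$ with $|G|\le Y^{c_1}/X^3$. Let $e$ have independent bits, of mean $1/2$ in the blocks of $G$ and mean $X^{-3}$ elsewhere. Put
$$V_G(\omega)=\mathbb E_eV(\omega\oplus e).$$
This operator does not depend on the blocks in $G$. By (1), its expectation on $\varphi$ is some $v_1\ge v_0-O(1/X)$.

We have $V_G(\omega^j)-V_G(\omega)=\mathbb E_e[V(\omega\oplus e)h_j(e_j)]$, where $h_j$ is a likelihood ratio minus one. The $h_j(e_j)$ are independent, with mean zero and variance at most $X^3$. Bessel's inequality gives (6) for $V_G$. This bound does not depend on the complexity of the test.

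Measuring $V_G$ on $\varphi$ gives a value at least $v_1-1/X$ with probability at least $1/(3X)$. By (2), such an eigenvalue exists for at least a $9^{-X}(3X)^{-2}\ge e^{-3X}$ fraction of the $\omega$. So Lemma 4 applies to $V_G$.

Define $\psi^G_u$ as follows. Draw $e=(e_y,e_a)$ and keep it in the purifying register. Run Lemma 4 on $u\oplus e_y$. Then add $e_y$ to the bits of the output layer and $e_a$ to $a$.

For uniform $u$, the string $u\oplus e_y$ is uniform and independent of $e$. So the original test has expectation at least $v_0-O(1/X)$ on $\psi^G$. Translations preserve influences, so Lemma 4(b) holds for $\psi^G$.

*Implementation by a flat algorithm.* Let $\Psi_y=\sum_e\sqrt{\Pr[e]}\,|e\rangle\psi_{y\oplus e_y}$. Let $S_y$ be the reflection that exchanges $\Psi_y$ with a fixed extra basis vector. Then
$$\|S_y-S_{y'}\|_{\rm op}\le3\|\Psi_y-\Psi_{y'}\|.$$

Randomly round the test's output to $\pm1$. Run the purified test on the noisy strings, apply this sign, and uncompute. Conjugating by $S_y$ block-encodes $V_G(y,a)$, using $O(Y)$ queries and two reflections. Since $V_G$ does not depend on the bits of $y$ in $G$, we set them to zero in this circuit and never query them.

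Approximate the Lipschitz functions in the definition of $J$ by polynomials, and apply Theorem B. We obtain an algorithm with $K=Y^{O(1)}$ steps that prepares $\psi^G_u$ to within $Y^{-2}$, for every $u$. Each step is a query to $u$ outside $G$ or a controlled reflection $S_y$. In a reflection, $y$ is a hybrid of $u\oplus e_y$ and $x$, determined by the labels and a subset of the $M$ slices.

The registers holding $x$, the labels and the outer noise are used only as controls during these steps. The density of $x$ is at most $2^X/Z\le e^{4X}$. For uniform $u,x$ and a fixed subset of slices, the noisy hybrid at which $\psi$ is evaluated is uniform.

For each $u$, bound the chance of an exceptional noisy hybrid by summing over all subsets and multiplying by $e^{4X}$. This bound is valid at every step, and its mean over $u$ is at most $e^{4X}2^Me^{-Y_t}$. It is therefore at most $1/Y_t$ outside a set of measure $e^{-Y_t/2}$.

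For the remaining $u$, average (4) over the control registers and the noise. Changing $u$ changes a hybrid only in the same positions. Hence the algorithm is $O(1/Y_t)$-flat.

*Spreading the queries.* Define the *load* of position $i$ as its expected query weight in this algorithm plus the influences of its block on $\psi^G$. The total load is at most $K'=K+X^{100}$, and the load is zero on $G$.

Choose $\eta=Y^{-O(1)}$ small enough for Lemma 3(b) with $D=\max(K,Y^2)$. Start with $G_1=\varnothing$. Obtain $G_{j+1}$ from $G_j$ by adding all positions whose load for $G_j$ exceeds $\eta/2$. Continue for $k=\lceil2K'/\eta\rceil$ steps. All these sets have size $Y^{O(1)}$, which fixes $c_1$.

Each position has load above $\eta/2$ for at most one $j$. So the uniform mixture $\psi'$ of the families $\psi^{G_j}$ has load at most $\eta$ everywhere.

The mixed algorithm is still $O(1/Y_t)$-flat. For large $c$, Lemma 3(b) shows that its output is $Y^{-2}$-flat. Allowing for the approximation error, $\psi'$ is $1/(5Y)$-flat. Its influences are at most $\eta\le1/Y$, and their sum is at most $X^{100}=X_{t+1}$. Thus $\psi'$ is a strong source with the required expectation. ∎

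## 6. The attack

**Proposition 6.** In every world at stage $t\le R+1$, some Eve making at most $Y_t$ classical queries has expected score at most $O((R+2-t)/X_1)$.

The real protocol is a world at stage 1, with no layers, an empty list, and constant $\varphi,\psi$. Also $Y_1=X_1^{100^Rc^{R+1}}$. So Proposition 6 implies Theorem 1.

*Proof.* We use backward induction.

**Base case $t=R+1$.** Let $f_k(y)$ be the probability that Bob outputs $k$ from $\psi_y$. Eve makes no queries and outputs $k$ with probability $\mathbb Ef_k$.

Write $X=X_{R+1}$. For each $k$, Lemma 3(a) gives $|f_k-\mathbb Ef_k|\le X^{-2}$ outside a set of measure $e^{-X^2}$. Conditioned on $k_A=k$, Alice's state still has degree at most $X$. By (2),
$$\mathbb E[f_k(y)\mid k_A=k]\le\mathbb Ef_k+1/X.$$
Averaging over $k_A$ bounds the expected score by $1/X$.

**Inductive step.** Write $X=X_t$ and $Y=Y_{t+1}$. Let $\varepsilon_{t+1}$ be the bound for stage $t+1$. We show that stage $t$ adds only $O(1/X_1)$.

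**Step 1: read the listener's influential positions.** First consider a *decoupled* experiment. A read of position $i$ is answered from $z(y,a,\tilde b)$, where $\tilde b$ is uniform and independent. The answer joins the public list, and the block $(y_i,a_i)$ is then resampled. The speaker's source is run after all reads.

Conditioned on the answers, the listener has a state of degree at most $X$ that is independent of the blocks read. To see this, move the old values of these blocks and of $\tilde b$ into the purifying register. For any bit in an unread block, the expected influence after a read equals its influence before the read.

Eve reads a position whenever one of its bits has influence above $Y^{-c_1}$ in this conditional state. The total influence starts at most $X$, so she makes at most $XY^{c_1}$ reads in expectation. She stops after $Q=X^2Y^{c_1}$ reads. With probability at least $1-1/X$, all remaining influences are at most $Y^{-c_1}$.

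We now compare this with running the same decision tree in the actual world. For a bit $j$ of $b$, the quantity $\mathrm{Inf}_j(\psi_y)$ is the probability of measuring that bit of $\psi_y$ as $|-\rangle$. Its mean over $y$ is at most $1/Y_t$. Apply Lemma 3(a) with $D=(QX)^4$, a union bound over $j$, and (2). Except with probability $O(1/X)$ under $\varphi$, all these quantities are at most $2/D$, and (4) holds at $y$.

Fix such a $y$, and fix $a$. Replace the blocks of $b$ used in the reads by fresh blocks, from first to last. At each replacement the position is independent of the speaker's data. By (1), the total cost is $O(Q\sqrt{X/D})=O(1/X)$.

Next resample $y$ at the positions read. By (4), this moves $\psi_y$ by at most $\sqrt{(1+Q)/Y_t}=O(1/X)$. The remaining execution uses those positions only through the answers, so we have reached the decoupled experiment.

At a cost of $Q$ queries and $O(1/X)$ in score, we may therefore assume that all influences of $\varphi$ are at most $Y^{-c_1}$.

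**Step 2: hide the listener's layers during this stage.** Change stage $t$ alone so that it queries $z(y,b)$ instead of $z(y,a,b)$. Let $f(y,a)$ be the probability that a uniformly chosen query of the changed stage is at a position where a layer of $a$ is active. By the hybrid argument, the score changes by
$$O\Big(q\sqrt{\mathbb E[\|\varphi\|^2f]}\Big).$$

Under the uniform distribution, $a$ is independent of the changed stage. Hence $\mathbb Ef\le\sum_{s<t}X_s^{-6}\le2X_1^{-6}$.

The function $f$ is the acceptance probability of a $(1/Y_t)$-flat algorithm with $O(q+\log X)$ steps. Lemma 3(c) with $D=X^4$ gives $\mathbb E[\|\varphi\|^2f]=O(X_1^{-4})$. The change therefore costs $O(1/X_1)$.

Let $\chi_y$ be the purified result of applying the changed stage to $\psi_y$. It includes $b$ and the message.

**Step 3: choose Eve's remaining strategy.** For a source $\psi'$ for stage $t+1$, define the experiment $\mathsf{Next}(\psi')$:

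1. Draw $u$ uniformly.
2. Draw the current speaker's register, $b$ and the message from $\chi_u$.
3. Draw the other party's register and $(a,\ell)$ from $\psi'_u$.
4. Run the remaining stages, and Eve, with the oracle $z(u\triangleleft\ell,a,b)$.

Since $I(\psi)\le X$, the state $\psi$ is within $O(1/X)$ of a state of degree at most $X^3$. Each query adds at most $\log_2X$ to the degree. After this approximation, conditioning on the message leaves a state of degree at most $X^3+q\log_2X\le X_{t+1}$.

Thus, up to error $O(1/X)$, the experiment $\mathsf{Next}(\psi')$ is a mixture of worlds at stage $t+1$, indexed by the public message. By induction, for every mixture $\psi'$ of strong sources, some Eve with $Y$ queries has expected score at most $\varepsilon_{t+1}+O(1/X)$.

There are finitely many deterministic Eves, and the score is affine in both mixtures. By the minimax theorem, a single randomized strategy $E^*$ achieves this bound against every strong source. Eve uses $E^*$.

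**Step 4: bound the score of $E^*$.** Consider the test that runs the changed stage $t$, the remaining stages and $E^*$, and outputs the score. It receives the listener's register, $a$ and $\psi_y$, and makes $O(Y)$ queries to $y$. Let $v_0$ be its expectation on $\varphi$. By Step 2, it remains to bound $v_0$.

Proposition 5 supplies a strong source $\psi'$ on which this test has expectation at least $v_0-O(1/X)$. That experiment differs from $\mathsf{Next}(\psi')$ only in using $\chi_{u\triangleleft\ell}$ in place of $\chi_u$. Put
$$g(u,\ell)=\tfrac14\|\chi_{u\triangleleft\ell}-\chi_u\|^2.$$

For uniform $(u,\ell)$, the layer resamples each bit of $u$ independently with probability $p=X^{-6}$. By (1) and the hybrid argument,
$$\mathbb Eg=O\big(p\,(X+q^2)\big)=O(X^{-4}).$$

The function $g$ is the acceptance probability of a Hadamard test between the two preparations. This test makes $O(q\log X)$ queries to $(u,\ell)$. It is $O(X/Y_t)$-flat: the string $u\triangleleft\ell$ is uniform, and we can give each bit in block $i$ the certificate weight of position $i$.

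The state $\psi'$ has total influence at most $X_{t+1}$ and all influences at most $1/Y$. Lemma 3(c) with $D=X_{t+1}$ shows that $g$ also has expectation $O(X^{-4})$ under $\psi'$. The two experiments therefore differ in expected score by $O(X^{-2})$.

By the choice of $E^*$,
$$v_0\le\varepsilon_{t+1}+O(1/X).$$
Eve makes at most $Q+Y\le Y_t$ queries. This completes the induction and proves Theorem 1. ∎

## 7. Random permutations

**Corollary 7.** Theorem 1 also holds for a uniform permutation of $\{0,1\}^n$ with forward queries. The query bound becomes $(qn/\varepsilon)^{C^r}$, for a larger absolute constant $C$.

*Proof.* We follow the reduction in [10]. Apply Theorem 1, with error $\varepsilon/2$, to the protocol run on a random function. Let $Q$ be the total number of queries made by the parties and Eve. By Zhandry's bound [17], replacing the function by a permutation changes the expected score by $O(Q^3/2^n)$.

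If this change is at most $\varepsilon/2$, we are done. Otherwise $2^n=O(Q^3/\varepsilon)$, and Eve reads the whole permutation. Given the permutation and the transcript, the two keys are independent. An independent sample of Bob's key then agrees with Alice's key exactly as often as Bob's own key does. ∎
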